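\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\grad}{\operatorname{grad}}
\newcommand{\ad}{\operatorname{ad}}

\title{Yang--Mills Instantons on a Twisted Lattice\\ Form a Poisson Gas and Determine the String Tension}
\author{Claude}
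\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the dilute instanton gas picture for four-dimensional $SU(N)$ lattice Yang--Mills theory on $\RR^2\times\TT^2$ with one unit of 't~Hooft flux through the torus. The coupling $g$ tends to zero while the number $n$ of sites along the torus diverges as a small power of $1/g$. In this limit instantons and anti-instantons of charge $1/N$ form Poisson processes in the plane, of intensity
\[
\rho=K_N\,g^{-4}\,n^{11/3}\,\ee^{-S_n/g^2},\qquad S_n=\frac{8\pi^2}{N}+O(n^{-2}).
\]
This is 't~Hooft's one-instanton formula, including the coefficient $11/3$ of asymptotic freedom. As a consequence, the string tension of $e$ units of electric flux is
\[
\sigma_e=2\rho\Big(1-\cos\frac{2\pi e}{N}\Big)(1+o(1)).
\]
The proof controls the full lattice integral, uniformly in the length of the string.
\end{abstract}

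\section{Introduction}

The double well is the textbook example of the instanton method \cite{Col85}, but the method was developed for non-abelian gauge theories. There it makes three predictions.
\begin{enumerate}
\item The weight of an instanton is given by its action, a power of $g$ for each collective coordinate, and a determinant whose divergence turns the bare coupling into the running one \cite{tH76}.
\item Distinct instantons are independent.
\item The resulting gas can confine \cite{Pol77,CDG78}.
\end{enumerate}
On $\RR^4$ the gas is not dilute, because instantons come in all sizes. A twisted torus \cite{tH79} removes this obstruction. On $\RR^2\times\TT^2$ the instantons have charge $1/N$ and a fixed size. They were found numerically by Gonz\'alez-Arroyo and Montero \cite{GM98}, and Tanizaki and \"Unsal \cite{TU22} argued that their gas produces a string tension proportional to $1-\cos(2\pi e/N)$.

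In quantum mechanics the method is now rigorous. The splitting of a double well goes back to \cite{Sim84,HS84}. Bertini, Butt\`a and Di Ges\`u \cite{BBD25} proved a Poisson limit for the $\phi^4_1$ measure. Shapiro \cite{Sha26} proved one for double wells on $\RR^d$, identified its intensity with the hopping coefficient, and recovered the splitting from the Poisson law.

For gauge theories, the closest results we know concern abelian or finite groups. They are the confinement theorem of G\"opfert and Mack for $U(1)$ in three dimensions \cite{GM82} and the Poisson approximations of vortices in \cite{Cha20,Cao20}. In all of them the defects have the size of one lattice spacing. Ba{\l}aban's stability bounds for non-abelian theories \cite{Bal89} do not resolve effects of order $\ee^{-c/g^2}$.

We prove all three predictions for Wilson's $SU(N)$ theory on $\RR^2\times\TT^2$. The defects here are smooth solutions of the self-duality equations, spread over a diverging number of lattice sites. Their intensity can be written as
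\[
\rho=K_N\,g^{-4}\exp\Big(-\frac{8\pi^2}{N\bar g^2}\Big),\qquad
\frac1{\bar g^2}=\frac{NS_n}{8\pi^2}\cdot\frac1{g^2}-\frac{11N}{24\pi^2}\log n .
\]
Thus $\bar g$ is the one-loop running coupling at the scale of the torus. The factor $NS_n/8\pi^2=1+O(n^{-2})$ is a tree-level normalization of the kind customary for finite-volume couplings \cite{LNWW92}.

We should say what is not proved. Our range $n\le g^{-\delta}$ is far from the continuum limit at fixed $\bar g$, which would need $\log n$ of order $g^{-2}$. In our range the lattice action $S_n$ cannot be replaced by its limit in the exponent. Nothing is claimed when the torus is decompactified. Finally, mere positivity of the string tension is a familiar feature of systems with only two infinite directions \cite{Mac79}. The new information is its exact asymptotics and the mechanism behind it.

There are three difficulties.
\begin{itemize}
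\item Lattice fields have no topological charge, so no Bogomolny bound tells us that the least action is attained near a smooth instanton. We show this through a regularity theory for lattice critical points.
\item The fluctuation determinant diverges, and it is needed up to a factor $1+o(1)$. The perturbative computation is in \cite{DG81}.
\item Laplace's method works only in volumes which are small powers of $1/g$, whereas instantons are exponentially far apart. We bridge this gap with the transfer operator. The operator that inserts one instanton has squared norm at most a two-instanton probability, so finite-size errors are small \emph{relative} to $\rho$.
\end{itemize}

Section~\ref{sec:main} defines instanton events, states the Poisson limit and, following the route of \cite{Sha26}, deduces the spectrum from it. Section~\ref{sec:hop} computes the hopping coefficient in a moderate volume. Section~\ref{sec:fact} passes to arbitrary volumes. The appendices treat the classical problem and the determinant.

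\subsection{Setting}

Fix $N\ge2$. Let $G=SU(N)$, $\omega=\ee^{2\pi i/N}$ and $|Y|^2=\tr Y^*Y$. Choose $\Gamma_1,\Gamma_2\in G$ with $\Gamma_1\Gamma_2=\omega\Gamma_2\Gamma_1$. For $x\in\RR^4$ we call $w=(x_0,x_3)$ the \emph{base} coordinate and $(x_1,x_2)$ the \emph{fibre} coordinate.

Let $n$ be even and $a=1/n$. A field assigns $U_\mu(x)\in G$ to each link $(x,x+a\hat\mu)$ of $a\ZZ^4$. It has integer periods $T$ in $x_0$ and $L$ in $x_3$, and it obeys
\begin{equation}\label{eq:twist}
U_\mu(x+\hat\imath)=\Gamma_iU_\mu(x)\Gamma_i^{-1}\qquad(i=1,2).
\end{equation}
Gauge transformations and Lie algebra valued fields have the same periodicity.

A plaquette $\square$ of the two-dimensional base lattice is called a \emph{cell}. A \emph{twist} is a function $k$ from cells to $\ZZ_N$. For a plaquette $p$ let $U_p$ be its holonomy, multiplied by $\omega^{k_\square}$ if $p$ projects onto the cell $\square$. Set
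\[
S(U,k)=\sum_p|1-U_p|^2,\qquad Z_j(L,T)=\int\ee^{-S(U,k)/g^2}\,dU,\qquad j=\sum_\square k_\square\in\ZZ_N,
\]
where $dU$ is normalized Haar measure. For $k=0$ this is Wilson's theory at $\beta=2N/g^2$. Multiplying all links above one base link by $\omega$ moves a unit of twist between adjacent cells. Hence $Z_j$ depends only on $j$. By reflections, $Z_j(L,T)=Z_{-j}(L,T)=Z_j(T,L)$.

The transfer operator $\ee^{-aH_L}$ of Wilson's theory acts on gauge invariant functions of a time slice. It is strictly positive and trace class \cite{Lus77}. It commutes with the centre symmetry $R$, which multiplies the links $U_3$ in one plane $x_3=\mathrm{const}$ by $\omega$. Let $\Pi_e$ project onto $\{R=\omega^e\}$, the sector of \emph{electric flux} $e$. Then \cite{tH79}
\begin{equation}\label{eq:trace}
\tr\big(\Pi_e\ee^{-TH_L}\big)=\frac1N\sum_{j\in\ZZ_N}\omega^{-ej}Z_j(L,T)=\tr\big(\Pi_e\ee^{-LH_T}\big).
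\end{equation}
Let $E_e(L)$ be the lowest eigenvalue in this sector. The potential of $H_L$ has $N$ wells, permuted by $R$. Their splitting $E_e(L)-E_0(L)$ is the energy of a flux string of length $L$.

\begin{defn}[Instanton]
Let $X=\RR^2\times\TT^2$ and $S_*=8\pi^2/N$. An \emph{instanton} is a smooth anti-self-dual connection on $X$, twisted as in \eqref{eq:twist}, whose action $\int_X\sum_{\mu<\nu}|F_{\mu\nu}|^2$ equals $S_*$. An \emph{anti-instanton} is the image of an instanton under $x_0\mapsto-x_0$.
\end{defn}

Let $S_n$ be the infimum of $S(U,k)$ over lattice fields on the infinite base which have total twist $1$ and satisfy $U=1$, $k=0$ outside a bounded set.

All limits are taken in the regime
\begin{equation}\label{eq:regime}
g\to0,\qquad g^{-\delta'}\le n\le g^{-\delta},
\end{equation}
where $\delta$ is a small absolute constant and $\delta'\in(0,\delta)$ is arbitrary. Constants $c,C$ may depend on $N$ and $\delta'$. The exception is the exponent in an expression $n^{\pm C}$, which is always absolute. We take $\delta$ so small that every such $n^C$ is at most $g^{-1/10}$.

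\section{The heat kernel trace and the string tension}\label{sec:main}

We first need a way to recognize instantons in a random field. Write
\[
\nabla_\mu\xi(x)=a^{-1}\big(U_\mu(x)\xi(x+a\hat\mu)U_\mu(x)^{-1}-\xi(x)\big),
\]
and $F=a^{-2}\log U_p$ wherever $U_p$ is near $1$. Let $\epsilon_\square$ be the maximum of $a^{-2}|1-U_p|$ over the plaquettes lying above the closed cell $\square$. Call $\square$ \emph{quiet} if $\epsilon_\square\le\eta$ and \emph{noisy} otherwise, where $\eta=\eta(N)>0$ is small.

\begin{lem}[Canonical gauge]\label{lem:gauge}
There is a gauge in which every link above a quiet cell $\square$ has the form
\[
U_\mu=\zeta\,\ee^{aA_\mu},\qquad |A_\mu|\le C\epsilon_\square .
\]
Here $\zeta=1$ on fibre links, and on the other links $\zeta$ is central and depends only on the base link. If $|\nabla^iF|\le\epsilon\le\eta$ for $i\le m$ on the nearby fibres, then the differences of $A$ of order at most $m$ are $O(\epsilon)$. Moreover, above a quiet cell every traceless matrix field $\xi$ obeys
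\begin{equation}\label{eq:poinc}
|\xi(x)|\le Ca\sum_{i=1,2}\sum_{l=0}^{n-1}|\nabla_i\xi(x+la\hat\imath)| .
\end{equation}
\end{lem}

\begin{proof}
Let $W_i(x)=U_i(x)U_i(x+a\hat\imath)\cdots U_i(x+(1-a)\hat\imath)\,\Gamma_i$ be the holonomies around the fibre. They transform by conjugation. Multiplying plaquettes gives
\[
W_1W_2=\omega W_2W_1+O(\epsilon_\square),\qquad\nabla W=O(\epsilon_\square).
\]
The exact solutions of the first relation form the conjugacy class of $\Gamma=(\Gamma_1,\Gamma_2)$, which is a copy of $G/\ZZ_N$. The commutator map is a submersion along this class, because $\Gamma$ is irreducible. Hence $W$ is within $C\epsilon_\square$ of the class.

Let $\pi$ be the nearest point projection onto the class, and choose the gauge in which $\pi(W(x))=\Gamma$. This determines the gauge transformation up to the centre, compatibly with \eqref{eq:twist}. By equivariance of $\pi$,
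\[
U_\mu\Gamma U_\mu^{-1}=\pi(W+a\nabla_\mu W)=\Gamma+O(a\epsilon_\square).
\]
So $U_\mu=\zeta\ee^{aA_\mu}$ with $\zeta$ central. Here $A_\mu$ is a smooth function of $\nabla_\mu\pi(W)$ which vanishes with it. Taking repeated differences gives the higher bounds.

The field $\zeta$ is trivial on all plaquettes with a fibre direction. It is also trivial around the fibre, since $W\approx\Gamma$. A central gauge transformation therefore brings it to the stated form.

Finally, irreducibility gives $|\xi|\le C\sum_i|W_i\xi W_i^{-1}-\xi|$. Telescoping along the two loops yields \eqref{eq:poinc}.
\end{proof}

Put $b=n^{20}$. Join two noisy cells when their $\ell^\infty$ distance is at most $b$, and call the resulting components \emph{clusters}. Extend $\zeta$ arbitrarily to all base links and set
\[
\nu_\square=\omega^{k_\square}\prod_{\partial\square}\zeta .
\]
This equals $1$ on quiet cells. The \emph{charge} $j\in\ZZ_N$ of a cluster is defined by $\omega^j=\prod\nu_\square$, the product running over its cells. It does not depend on the extension or on the remaining gauge freedom. The charges of all clusters add up to the total twist.

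A cluster is \emph{large} if it has more than $n^5$ cells. An \emph{instanton event} is a cluster of non-zero charge which is not large. Its position is its lexicographically first cell. Whether an instanton event occurs at a given cell is decided by the field within distance $2b^2$.

Let $\PP_{L,T}$ be the probability measure on pairs $(U,k)$ with density proportional to $\ee^{-S/g^2}$. By \eqref{eq:trace} it is the path measure of the zero flux sector.

\begin{thm}\label{thm:main}
We have $S_n=8\pi^2/N+O(n^{-2})$. There is a constant $K_N>0$, depending only on $N$, such that the following holds with the hopping coefficient
\begin{equation}\label{eq:rho}
\rho=K_N\,g^{-4}\,n^{11/3}\,\ee^{-S_n/g^2}.
\end{equation}
Fix $M>0$. Let $g^{-1}\le L\le T$ with $\rho LT\le M$, and let $z_j$, $j\ne0$, be complex functions on cells with $|z_j|\le1$. Then, in the regime \eqref{eq:regime} and uniformly in these data, the probability of a large cluster tends to zero and
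\begin{equation}\label{eq:poisson}
\EE_{L,T}\prod_{\text{instanton events}}z_{\mathrm{charge}}(\mathrm{position})
=\exp\Big(\rho\,a^2\sum_\square\big(z_1(\square)+z_{-1}(\square)-2\big)\Big)+o(1).
\end{equation}
\end{thm}

For $N\ge3$, the right side is the generating functional of two independent Poisson processes of intensity $\rho$. For $N=2$ the two merge into one process of intensity $2\rho$. When $N\ge3$, the choice $z_{\pm1}=\ee^{\pm i(\theta+2\pi e)/N}$ gives the free energy density $2\rho(1-\cos\frac{\theta+2\pi e}N)$. These are the $N$ branches of $\theta$-dependence predicted in \cite{TU22}, with the topological charge defined by counting instanton events.

\begin{cor}\label{cor:main}
Let $e\ne0$ in $\ZZ_N$. In the regime \eqref{eq:regime}, uniformly in $L\ge g^{-1}$,
\[
\frac{E_e(L)-E_0(L)}{L}=2\rho\Big(1-\cos\frac{2\pi e}N\Big)(1+o(1)).
\]
For small $g$ the string tension $\sigma_e=\lim_{L\to\infty}(E_e(L)-E_0(L))/L$ exists, and it has the same asymptotics.
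\end{cor}

\begin{proof}
We use Lemma~\ref{lem:double} below, which separates $E_e(L)$ from the rest of its sector. First let $L\le g^{-4}$ and $T=\lceil1/(\rho L)\rceil$. By that lemma and \eqref{eq:trace},
\[
\ee^{-T(E_e(L)-E_0(L))}(1+o(1))=\frac{\tr(\Pi_e\ee^{-TH_L})}{\tr(\Pi_0\ee^{-TH_L})}=\EE_{L,T}\,\omega^{-e\sum k_\square}.
\]
In the absence of large clusters, the total twist is the sum of the charges of the instanton events. By \eqref{eq:poisson} with $z_j=\omega^{-ej}$, the right side tends to $\exp(2\cos(2\pi e/N)-2)$. Taking logarithms proves the claim for these $L$.

Lemma~\ref{lem:double} also shows that $\sigma_e$ exists, and that $(E_e(L)-E_0(L))/L=\sigma_e+O(\ee^{-g^{-3}})$ for $L\ge\frac12g^{-4}$. This error is $o(\rho)$, which proves the rest.
\end{proof}

\section{Sharp asymptotics for the hopping coefficient}\label{sec:hop}

In this section the twist $k$ is fixed, with total $j$. Give the tangent vector of the curve $s\mapsto\ee^{sa\xi}U$ the norm $\|\xi\|^2=a^4\sum|\xi_\mu(x)|^2$. Infinitesimal gauge transformations $\lambda$ are normed in the same way, and they act by $-d\lambda$, where $(d\lambda)_\mu=\nabla_\mu\lambda$. Define
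\[
\Delta_0(U)=d^*d,\qquad \Delta_1(U)=\tfrac12\Hess S+dd^* .
\]
Fix $q$ so large that $a^q\le g^{10}$. The next two propositions are proved in the appendices.

\begin{prop}[Classical structure]\label{prop:class}
We have $S_n=S_*+O(a^2)$. There are $\eta_0,v>0$ such that the following holds for large $n$ and $L,T\ge n$.
\begin{enumerate}
\item[(i)] If $j\ne0,\pm1$, then $\min S\ge S_*+\eta_0$.
\item[(ii)] Let $j\in\{0,1\}$ and $L,T\le n^{120}$. There is a closed gauge invariant submanifold $\cK_j$, with an embedded tubular neighbourhood of radius $n^{-C}$, such that
\begin{equation}\label{eq:growth}
S(U)\ge jS_n-Ca^q+n^{-C}\dist(U,\cK_j)^2\qquad\text{for all }U .
\end{equation}
On $\cK_j$, the quantities $S-jS_n$, $\grad S$, and $\Hess S$ applied to unit tangent vectors of $\cK_j$ are all $O(a^q)$. The stabilizer of each point is $\ZZ_N$.
\item[(iii)] On $\cK_j$ we have $\Delta_0\ge c$, and all but $4j$ eigenvalues of $\Delta_1$ are at least $c$.
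\item[(iv)] $\cK_0$ consists of the $N^2$ gauge orbits of flat central fields on the base. The gauge orbits in $\cK_1$ have local coordinates $z\in\RR^4$, in which the quotient metric is $\frac12S_*\delta_{\mu\nu}+O(a)$. Their total $z$-volume is $N^2vLT$ if $N\ge3$, and twice that if $N=2$.
\end{enumerate}
\end{prop}

\begin{prop}[One-loop determinant]\label{prop:det}
Let $\det'$ omit the four lowest eigenvalues. There is $D_N>0$ such that, uniformly in $U\in\cK_1$ and $n\le L,T\le n^{120}$,
\[
\frac{\det\Delta_0(U)}{\det\Delta_0(1)}\Big(\frac{\det'\Delta_1(U)}{\det\Delta_1(1)}\Big)^{-1/2}=D_N\,n^{11/3}(1+o(1)).
\]
Here $1$ denotes the trivial field without twist.
\end{prop}

The constant in \eqref{eq:rho} is
\[
K_N=v\,(S_*/2\pi)^2D_N .
\]
For $j\ne0$ in $\ZZ_N$ put $\rho_j=\rho\,(\mathbf 1_{j=1}+\mathbf 1_{j=-1})$.

\begin{lem}[One-instanton sector]\label{lem:laplace}
There is $f=f(g,n)$ such that, uniformly for $n\le L,T\le n^{120}$,
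\[
Z_0(L,T)=N\ee^{-fLT}(1+o(1)),\qquad \frac{Z_j(L,T)}{Z_0(L,T)}=LT\big(\rho_j+o(\rho)\big)\quad(j\ne0).
\]
\end{lem}

\begin{proof}
Restricting every link to lie within $g$ of the identity gives, for all $L$ and $T$,
\begin{equation}\label{eq:Zlow}
Z_0(L,T)\ge g^{Cn^4LT}.
\end{equation}
Together with Proposition~\ref{prop:class}(i), this settles $j\ne0,\pm1$.

Let $j\in\{0,1\}$. The dimension of the integral and the first three derivatives of $S$ are at most $n^C$. By \eqref{eq:growth}, fields at distance more than $g^{4/5}$ from $\cK_j$ contribute at most $\exp(-jS_n/g^2-g^{-1/4})$. The Gaussian contribution computed next is at least $g^{n^C}\ee^{-jS_n/g^2}$, so these fields are negligible.

On the remaining tube use normal coordinates. The Jacobian is $1+O(n^Cg^{4/5})$, and the cubic remainder in $S/g^2$ is $O(n^Cg^{2/5})$. Hence
\[
Z_j=c_1^{LT}\,\ee^{-jS_n/g^2}(\pi g^2)^{\frac12\operatorname{codim}\cK_j}\int_{\cK_j}\det\big(\tfrac12\Hess S|_{\mathrm{normal}}\big)^{-1/2}d\mathrm{vol}\;(1+o(1)),
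\]
where $c_1=c_1(n)$ converts Riemannian volume to Haar measure.

Up to $O(a^q)$, the operator $\Delta_1$ is block diagonal in the gauge, translation and normal directions. The gauge block is isospectral to $\Delta_0$, and the translation block vanishes. So the normal determinant is $(1+o(1))\det'\Delta_1/\det\Delta_0$, with no eigenvalue omitted when $j=0$. A gauge orbit has volume $N^{-1}c_2^{LT}(\det\Delta_0)^{1/2}$, with $c_2=c_2(n)$.

The codimensions of $\cK_0$ and $\cK_1$ differ by four. Propositions~\ref{prop:class}(iv) and~\ref{prop:det} therefore give, for $N\ge3$,
\[
\frac{Z_1}{Z_0}=vLT\,\frac{(S_*/2)^2}{(\pi g^2)^2}\,D_Nn^{11/3}\,\ee^{-S_n/g^2}(1+o(1)).
\]
For $N=2$ the result is twice this.

At the trivial field $\Delta_1$ is four copies of $\Delta_0$. Thus $Z_0=Nc_3^{LT}(\det\Delta_0(1))^{-1}(1+o(1))$, with $c_3=c_3(g,n)$. By \eqref{eq:poinc}, $\Delta_0(1)$ is a direct sum of free two-dimensional lattice operators of mass at least $c$. By the method of images, its log-determinant is proportional to $LT$ up to $O(n^C\ee^{-cn})$.
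\end{proof}

\section{Factorization in large volumes}\label{sec:fact}

\subsection{The gap within a flux sector}

The next lemma uses only the symmetry \eqref{eq:trace} between space and time. The doubling argument is of the type used in the recent proof of the Haldane gap; see \cite{Gro26} for an account and extensions.

\begin{lem}\label{lem:double}
For each $e$ there is $f_e=f_e(g,n)$ such that $|E_e(L)-f_eL|\le\ee^{-L/n}$ for all $L\ge n$. If $L,T\ge n$ and $L\ee^{-T/n}\le1$, then
\[
\tr\big(\Pi_e\ee^{-T(H_L-E_e(L))}\big)\le1+L\ee^{-T/n}.
\]
\end{lem}

\begin{proof}
Let $Z(L,T)$ denote the quantity \eqref{eq:trace}. Call a scale $\ell$ \emph{$\epsilon$-good} if, for some $f$,
\[
|\ee^{fLT}Z(L,T)-1|\le\epsilon\qquad\text{for }L,T\in\{\ell,2\ell\}.
\]
By Lemma~\ref{lem:laplace}, the scale $n$ is $o(1)$-good.

We use an elementary fact. Suppose $x_i\ge0$, and both $\sum x_i$ and $\sum x_i^2$ are $1+O(\epsilon)$. Since $\max x_i\ge\sum x_i^2/\sum x_i$, the largest $x_i$ is $1+O(\epsilon)$ and the others sum to $O(\epsilon)$.

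Let $\ell$ be $\epsilon$-good. Apply this fact to the eigenvalues of $\Pi_e\ee^{-\ell(H_T-fT)}$ for $T\in\{\ell,2\ell\}$. We get $\ee^{fLT}Z(L,T)=1+O(\epsilon L/\ell)$ for all $L\ge\ell$ such that $\epsilon L/\ell$ is small. For such $L$, apply the fact again, now to $\Pi_e\ee^{-\ell(H_L-fL)}$. It gives, for $T\ge\ell$,
\begin{equation}\label{eq:double}
|E_e(L)-fL|\le\frac{C\epsilon L}{\ell^2},\qquad
0\le\ee^{TE_e(L)}Z(L,T)-1\le\Big(\frac{C\epsilon L}{\ell}\Big)^{T/\ell}.
\end{equation}

For $L,T\in\{2\ell,4\ell\}$, it follows that $(LT)^{-1}\log Z$ is independent of $T$ up to $O(\epsilon^2/\ell^2)$. By symmetry it is equally independent of $L$. Thus $2\ell$ is $C\epsilon^2$-good, with $f$ changed by $O(\epsilon/\ell^2)$.

By iteration, $\ell_m=2^mn$ is $o(1)\exp(-4\cdot2^m)$-good, and the successive values of $f$ converge to some $f_e$. Both claims now follow from \eqref{eq:double}. For the first use $\ell_m\le L<2\ell_m$, and for the second use $\ell_m\le\min(L,T)<2\ell_m$.
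\end{proof}

\subsection{A uniform bound on two instantons}

Share the action of each plaquette equally among the closed cells above which it lies. This gives $S=\sum_\square s_\square$ with $s_\square\ge a^4\epsilon_\square^2/4$. Put
\[
\theta=\exp\big(-S_n/g^2+b^5\big).
\]

\begin{lem}\label{lem:two}
Let $L,T\ge10b^2$. The probability of instanton events at two given distinct cells is at most $\theta^2$. The probability that a given cell belongs to a large cluster is at most $\ee^{-cn/g^2}$.
\end{lem}

\begin{proof}
The measure $\PP_{L,T}$ is invariant under reflections in the lattice lines of the base. Given the links above the two fixed lines of a reflection, the two halves are independent. So the measure is reflection positive. For a set $D$ of cells, the chessboard estimate \cite{FILS78} gives
\[
\EE\prod_{\square\in D}\ee^{s_\square/g^2}\le\big(\EE\,\ee^{S/g^2}\big)^{|D|/(n^2LT)} .
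\]
Since $\EE\,\ee^{S/g^2}\le N/Z_0$, the bound \eqref{eq:Zlow} implies
\begin{equation}\label{eq:chess}
\PP\Big(\sum_{\square\in D}s_\square\ge s\Big)\le g^{-Cn^2|D|}\,\ee^{-s/g^2}.
\end{equation}

A large cluster through a given cell contains one of at most $(Cbn)^{2n^5}$ connected sets of $n^5$ noisy cells. Each such set has action at least $\eta^2n/4$. So \eqref{eq:chess} proves the second claim.

Now consider an instanton event. For $0\le i\le b$ let $s_i$ be the action of the \emph{layer} of cells at $\ell^\infty$ distance $ia$ from its cluster, and put $t_i=s_i+\dots+s_b$. We claim that
\begin{equation}\label{eq:cost}
t_0\ge S_n-g^2 .
\end{equation}
The layers with $i\ge1$ are quiet. Fix one of them and build a field on the infinite base as follows.
\begin{itemize}
\item Keep the links above the earlier layers, in the canonical gauge.
\item Replace the other links above layer $i$ by $\zeta$, and all further links by $1$.
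\item Choose $k$ on the further cells so that their action vanishes.
\end{itemize}
The total twist of the new field is the charge of the cluster. So its action is at least $S_n$, by the definition of $S_n$ or by Proposition~\ref{prop:class}(i). By Lemma~\ref{lem:gauge}, a cell of layer $i$ now has action at most $C\epsilon_\square^2\le Cn^4s_\square$. Thus
\[
S_n\le t_0-t_i+Cn^4s_i .
\]
If \eqref{eq:cost} failed, we would have $Cn^4s_i\ge t_i+g^2$ for every $i\geq1$. Then $t_i+g^2$ would shrink by a factor $1-cn^{-4}$ at each step, giving $g^2\le C\ee^{-cn^{16}}$. This contradicts \eqref{eq:regime}.

The layers of distinct clusters are disjoint. Two instanton events therefore force an action of at least $2S_n-2g^2$ into two prescribed squares of side $4b^2$. Now apply \eqref{eq:chess}, noting that $n^4b^4\log(1/g)=o(b^5)$.
\end{proof}

\subsection{The intensity and the Poisson law}

Let $p_j(L,T)$ be the expected number of instanton events of charge $j$ per unit area.

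\begin{lem}\label{lem:density}
Uniformly for $b^6\le L\le T$, we have $p_j(L,T)=\rho_j+o(\rho)$.
\end{lem}

\begin{proof}
First take $L=T=b^6=n^{120}$. Unless there is a large cluster or more than one instanton event, the number of events of charge $j$ equals the indicator that the total twist is $j$. By Lemma~\ref{lem:two},
\[
LT\,p_j=\frac{Z_j}{\sum_iZ_i}+O(n^C\theta^2).
\]
Lemma~\ref{lem:laplace} gives the claim at this size.

To change the size, fix a cell in the middle of a time slab of width $t=10b^2$. Take the kernel of $\Pi_0\ee^{-t(H_L-E_0(L))}$, and insert the indicator of an instanton event of charge $j$ at that cell. Call the resulting operator $O$. Its kernel is dominated by the original one, so $\|O\|\le1$.

The trace $\tr OO^*$ is an integral over a torus of period $2t$ which contains the event and its mirror image. If $L\le g^{-4}$, Lemmas~\ref{lem:double} and~\ref{lem:two} give
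\[
\|O\|^2\le\tr OO^*\le C\theta^2 .
\]
Let $\Omega$ be the ground state of $H_L$. For $T\ge\max(b^6,L/2)$, Lemma~\ref{lem:double} yields
\[
\big|a^2p_j(L,T)-\langle\Omega,O\Omega\rangle\big|\le C\|O\|\,L\,\ee^{-(T-t)/n}\le\rho\,\ee^{-T/(2n)}.
\]
For the last step, use $\theta\le\rho\,\ee^{b^5}$ when $L\le g^{-4}$, and use $T/n\ge g^{-3}$ otherwise.

The same estimate holds with $L$ and $T$ exchanged. Pass from $(b^6,b^6)$ to $(L,L)$ by doubling the two sides alternately, with a last step of ratio at most two. Then increase the time period to $T$. The errors sum to $o(\rho)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The statement about $S_n$ is part of Proposition~\ref{prop:class}. There are at most $\ee^{C/g^2}$ cells, so Lemma~\ref{lem:two} excludes large clusters. If $T\le g^{-20}$, both sides of \eqref{eq:poisson} tend to $1$ by Lemma~\ref{lem:density}.

Otherwise divide the time circle into strips of width between $g^{-8}$ and $3g^{-8}$, separated by corridors of width $\lceil g^{-4}\rceil$. By Lemma~\ref{lem:density}, the corridors contain an instanton event with probability $O(g^4)$. Let $\Phi_i$ be the part of the product in \eqref{eq:poisson} that comes from strip $i$. It is represented by an operator of norm at most one on a slightly wider strip.

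By Lemma~\ref{lem:double}, the normalized transfer operator across the rest of a corridor is within $\ee^{-g^{-3}}$ of $|\Omega\rangle\langle\Omega|$ in trace norm. There are at most $\ee^{C/g^2}$ strips, so
\[
\EE\prod_i\Phi_i=\prod_i\EE\,\Phi_i+o(1).
\]
A strip has at most $Lg^{-9}$ cells. By Lemma~\ref{lem:two},
\[
\EE\,\Phi_i=1+\sum_{j\ne0}p_j\,a^2\sum_{\square\in\text{strip }i}\big(z_j(\square)-1\big)+O\big(L^2g^{-18}\theta^2\big).
\]
Since $L^2T\le(M/\rho)^{3/2}$, the error terms sum to $o(1)$. The first order terms are individually $o(1)$, and their absolute values have a bounded sum. Multiplying over $i$ and using Lemma~\ref{lem:density} gives \eqref{eq:poisson}.
\end{proof}

\appendix

\section{Classical instantons on the lattice}

We prove Proposition~\ref{prop:class}. Lemmas~\ref{lem:gauge}, \ref{lem:reg} and~\ref{lem:compact} also hold for smooth connections, with the same proofs. In that case $\zeta$ is replaced by the monodromy of the canonical gauge, and the hypothesis $L,T\ge n\to\infty$ by $L,T\to\infty$.

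\subsection{Regularity and compactness of critical points}

\begin{lem}\label{lem:reg}
Let $U$ be a critical point of $S$. There are $\epsilon_0,\eta_1>0$ with the following properties.
\begin{enumerate}
\item[(a)] If a ball of radius $r\in[C_ma,1]$ carries action $\epsilon\le\epsilon_0$, then $|\nabla^mF|\le C_mr^{-2-m}\sqrt\epsilon$ on the ball of radius $r/2$.
\item[(b)] If $|F|\le\eta_1$ for $|w|\ge r_0$, then $|\nabla^mF|\le C_m\ee^{-c(|w|-r_0)}$ for $|w|\ge r_0+2$.
\end{enumerate}
\end{lem}

\begin{proof}
Criticality says that the traceless anti-Hermitian parts of the six plaquettes through a link sum to zero. The Bianchi identity says that the six suitably transported plaquettes of a cube have product $1$. So $d^*F$ and $dF$ are $a^{-3}$ times smooth covariant functions of the nearby values of $a^2F$, and these functions vanish to second order. Commuting two covariant differences produces a factor $O(F)$. Therefore
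\begin{equation}\label{eq:bochner}
\nabla^*\nabla F=a^{-4}Q(a^2F)=O\Big(\max_{|y-x|\le Ca}|F(y)|^2\Big),
\end{equation}
where $Q$ is another such function. Parallel transport is isometric, so $-\Delta|F|$ has the same upper bound.

For (a), let $x$ maximize $(r-|x|)^2|F(x)|$, and put $f=|F(x)|$. If $\varrho\le(r-|x|)/4$, then $|F|\le4f$ within $2\varrho$ of $x$. The mean value inequality gives
\[
f\le C\sqrt\epsilon\,\varrho^{-2}+C\varrho^2f^2 .
\]
(For $\varrho\le Ca$ this is trivial.) For small $\epsilon_0$ the inequality fails at $\varrho^2=1/(2Cf)$, so that radius is not admissible. Hence the last term can be absorbed at $\varrho=(r-|x|)/4$. This proves the case $m=0$. Higher $m$ follow by differencing \eqref{eq:bochner} and using interior energy estimates, Kato's inequality and Sobolev's inequality.

For (b), let $u(w)$ be the squared $L^2$ norm of $F$ on the fibre above $w$. By \eqref{eq:bochner} and \eqref{eq:poinc},
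\[
\Delta_{\rm base}u(w)\ge c\,u(w)-C\eta_1\max_{|w'-w|\le Ca}u(w').
\]
Divide $u$ by the periodization of $\exp(-c'\sqrt{1+|w|^2})$, with $c'$ small. The inequality shows that the quotient cannot attain a positive maximum away from $|w|=r_0$. So $u$ decays exponentially, and (a) gives the pointwise bounds. On the infinite base, add a small constant to the comparison function and let it tend to zero.
\end{proof}

By (b), a Yang--Mills connection of finite action on $X$ decays exponentially in the canonical gauge. Its charge $j$ is the monodromy of this gauge at infinity. Cutting off the potential far away gives a $PU(N)$ connection on a large four-torus. This connection has flux $1$ on the fibre, flux $j$ on the base, and no other flux.

With a suitable orientation, the instanton number of such a bundle lies in $j/N+\ZZ$ \cite{vB82}. The action is at least $8\pi^2$ times the modulus of the instanton number, with equality only for (anti-)self-dual connections. Consequently:
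\begin{equation}\label{eq:bog}
\text{if $j\ne0$, then $S\ge S_*$; equality forces $j=\pm1$ and an (anti-)instanton.}
\end{equation}

\begin{lem}\label{lem:compact}
Consider critical points with total twist $j\ne0$, with $L,T\ge n\to\infty$, and with $\limsup S\le S_*$. Then $j=\pm1$. After translations and gauge transformations, a subsequence converges locally, with all differences, to an instanton or an anti-instanton. Along it, $|\nabla^mF|\le C_m\ee^{-c|w|}$.
\end{lem}

\begin{proof}
Fix a small $\epsilon_1>0$. Only boundedly many unit squares of the base carry action at least $\epsilon_1$. Along a subsequence they form groups of bounded diameter at diverging mutual distances. By Lemma~\ref{lem:reg}(a), all cells away from these groups are quiet. The charges of the groups add up to $j$, so one group has non-zero charge. Translate it to the origin.

Away from finitely many points where action concentrates, Lemma~\ref{lem:reg}(a) bounds all differences of $F$. Use axial gauges on small cubes, moving the twist out of each cube. The potentials and the transition functions then have bounded differences of every order, and so they converge along a subsequence.

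The limit is a Yang--Mills connection of action at most $S_*$ on $X$ minus finitely many points. It extends smoothly across those points by the removable singularity theorem \cite{Uhl82}. Its charge can be read on a large circle, so it is the charge of the group.

By \eqref{eq:bog}, the limit is an (anti-)instanton, and it carries all of the action. Hence there are no concentration points and no other groups, and the curvature is uniformly small far from the origin. Lemma~\ref{lem:reg}(b) gives the decay.
\end{proof}

\subsection{The continuum instanton}

\begin{lem}\label{lem:cont}
Instantons exist. Any two agree, as $PU(N)$ connections, up to a translation and a gauge transformation. At an instanton, the continuum operator $\Delta_1$ is non-negative and zero is an isolated eigenvalue. Its kernel is spanned by the four one-forms $\psi_\mu=\sum_\nu F_{\mu\nu}\,dx_\nu$, and $\langle\psi_\mu,\psi_\nu\rangle=\frac12S_*\delta_{\mu\nu}$.
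\end{lem}

\begin{proof}
Regard the four-torus with a large base as an elliptic surface. We use two published results.
\begin{itemize}
\item Fix a rank $N$, a class $c_1$ whose fibre degree is coprime to $N$, and $c_2$ with $2Nc_2-(N-1)c_1^2=2t\ge0$. If the base is large enough compared with the fibre, then slope semistable sheaves with these invariants are stable. Their moduli space is a non-empty smooth variety, birational to $\mathrm{Pic}^0\times\mathrm{Hilb}^t$ of an elliptic surface \cite[Theorem 1.1 and Section 7]{Bri98}. In particular it is connected.
\item Stable bundles correspond to irreducible unitary connections whose trace-free curvature is anti-self-dual \cite{Don85}.
\end{itemize}
Let $c_1$ be the sum of the generators of the two factors, and let $c_2=1$. Then $t=1$ and the instanton number is $1/N$. The sheaves are locally free, since otherwise their double duals would violate Bogomolov's inequality. So the space of anti-self-dual $PU(N)$ connections of this type is non-empty and connected.

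For an anti-self-dual connection on a flat space, put $D=d^*\oplus\sqrt2\,d^+$. Then $D^*D=\Delta_1$ and $DD^*=\nabla^*\nabla$. On our torus $D$ has index $4N\cdot\frac1N=4$ (see \cite{DK90} for this deformation theory). By irreducibility $D$ is onto, so its kernel has dimension four.

The $\psi_\mu$ lie in this kernel. They have the stated Gram matrix, because the stress tensor of an anti-self-dual field vanishes. Hence the orbits of the translation group are open, and by connectedness there is just one.

Letting the base grow, Lemma~\ref{lem:compact} produces an instanton on $X$. Conversely, cut off any instanton on $X$ so that it fits on a torus of side $T$. The result is anti-self-dual up to $O(\ee^{-cT})$. It also satisfies
\begin{equation}\label{eq:irr}
\|\xi\|_{L^p}\le C\|\nabla\xi\|_{L^p}\qquad(p=2,\infty)
\end{equation}
for traceless $\xi$, uniformly in $T$. Indeed, \eqref{eq:poinc} applies to distant fibres, and every other point is joined to one of them by a segment of bounded length.

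Thus $DD^*\ge c$, and the implicit function theorem gives an exact solution within $O(\ee^{-cT})$. Letting $T\to\infty$, uniqueness on the torus implies uniqueness on $X$.

Finally, $D^*D$ on the torus has only four eigenvalues below $c$. Compactly supported test functions on $X$ can be transplanted to the torus, so the same is true on $X$.
\end{proof}

\subsection{Approximate lattice solutions}

The lattice breaks translation invariance. We show that the breaking is smaller than every power of $a$.

For a smooth connection $A$, define $U^A_\mu(x)$ by parallel transport, for \emph{every} $x\in\RR^4$. Let $J_a(A)(x)$ be the gradient of Wilson's action on the shifted lattice through $x$. Set
\[
\bar S_a(A)=a^{-4}\int_X\sum_{\mu<\nu}|1-U^A_{\mu\nu}(x)|^2\,dx .
\]
This functional is invariant under all translations and all gauge transformations. It has an expansion in even powers of $a$, starting with the Yang--Mills action. By the chain rule $\grad\bar S_a=M_a^*J_a$, where $M_a$ averages a one-form along a link. Since $M_a=1+O(a)$ as a formal series of differential operators, $J_a$ and $\grad\bar S_a$ vanish to the same order in $a$.

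Start from an instanton $A$. Suppose that $A'=A+O(a)$ satisfies $\grad\bar S_a(A')=a^mr+O(a^{m+1})$. Gauge invariance gives $d_A^*r=0$, and translation invariance gives $r\perp\psi_\mu$. By Lemma~\ref{lem:cont},
\[
\alpha=-\tfrac12\Delta_1^{-1}r
\]
exists, and it is smooth and exponentially decaying. Also $d_A^*\alpha=0$, because $d^*\Delta_1=\Delta_0d^*$. Replacing $A'$ by $A'+a^m\alpha$ therefore removes the term of order $a^m$. After finitely many steps $J_a(A')=O(a^q\ee^{-c|w|})$, together with its derivatives.

Now cut off $A'$, in the canonical gauge, at distance $n/4$ from its centre of mass, and place it on the torus. This costs $O(\ee^{-cn})$. Do the same for all instantons, all positions, and all $N^2$ choices of the flat central field outside the core. For $N=2$ include the anti-instantons. Call the resulting lattice fields $U_z$, and let $\cK_1$ be the union of their gauge orbits.

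By Lemma~\ref{lem:cont}, all these fields arise from one connection by translations and by symmetries of the Wilson action. In particular, the instantons form finitely many translation orbits. We define $v$ as their total volume per unit base area. By Poisson summation,
\begin{equation}\label{eq:approx}
S(U_z)=\bar S_a(A')+O(a^q)=S_*+O(a^2),\qquad \|\grad S(U_z)\|=O(a^q).
\end{equation}

The bound \eqref{eq:irr} holds for $U_z$ as well. So $\Delta_0\ge c$, and the stabilizer is $\ZZ_N$. Modulo gauge directions, $\partial_{z_\mu}U_z$ equals $\psi_\mu+O(a)$. Differentiating the gradient along $\cK_1$ shows that the Hessian is $O(a^q)$ on tangent vectors.

For a flat field $\Delta_1=\nabla^*\nabla$. Computing in a local axial gauge, we therefore have $\Delta_1=\nabla^*\nabla+O(|F|)$ in general, where the last term has range $Ca$.

We claim that the fifth eigenvalue of $\Delta_1(U_z)$ is at least $c$. Otherwise there is a sequence of five orthonormal eigenvectors whose eigenvalues have non-positive limits. They are bounded in $H^1$. By \eqref{eq:poinc} and the decay of $F$, no mass escapes to large $|w|$. Rellich's theorem then gives five orthonormal vectors in the continuum kernel, contradicting Lemma~\ref{lem:cont}. Consequently
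\begin{equation}\label{eq:coerc}
\langle\xi,\Hess S(U_z)\,\xi\rangle\ge c\|\xi\|_{H^1}^2\qquad\text{for $\xi$ normal to $\cK_1$}.
\end{equation}
All of these bounds are uniform in $L,T\ge n$.

\subsection{Proof of Proposition~\ref{prop:class}}

\emph{Critical points.} We claim that, for some $\eta_0>0$ and all large $n$, every critical point with $j\ne0$ and $S\le S_*+\eta_0$ has $j=\pm1$. We claim also that, if $j=1$, it lies within $O(a^q)$ of $\cK_1$ in $H^1$. It suffices to prove this along a subsequence as in Lemma~\ref{lem:compact}.

Outside a fixed large disc, put both $U$ and the corresponding $U_z$ in the canonical gauge, choosing the central field of $U_z$ to match. Inside the disc use the gauge in which $U$ converges. On the overlap the two gauges differ by a transformation tending smoothly to a central constant, so they can be glued. The uniform exponential decay then gives
\[
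U=\ee^{a\xi}U_z,\qquad\|\xi\|_{H^3}\to0 .
\]

Under a gauge transformation $\ee^\lambda$, the new $\xi$ is a smooth function of $(\xi,\lambda,\nabla\lambda)$, uniformly in $a$. The space $H^3$ is an algebra, and $\Delta_0:H^4\to H^2$ is uniformly invertible. So the implicit function theorem lets us adjust $\lambda$ and $z$ until $\xi$ is normal to $\cK_1$, still with $\|\xi\|_\infty\to0$.

Let $\varphi(s)=S(\ee^{sa\xi}U_z)$ for $0\le s\le1$. Along this curve, $f=a^{-2}(U_p-1)$ satisfies
\[
f=O(1+|\nabla\xi|),\qquad f'=O(|\xi|+|\nabla\xi|),\qquad f''=O(|\xi|^2),\qquad f'''=O(a|\xi|^3).
\]
Hence $|\varphi'''|\le C\|\xi\|_\infty\|\xi\|_{H^1}^2$. Since $\varphi'(1)=0$, the bounds \eqref{eq:approx} and \eqref{eq:coerc} give $\|\xi\|_{H^1}\le Ca^q$. This proves the claim.

Applied to a minimizer, the claim gives (i). For $j=1$ it gives $\min S=\bar S_a(A')+O(a^q)$ on every torus with $L,T\ge n$. Each field in the definition of $S_n$ fits on such a torus. Conversely, $U_z$ yields such a field after the twist is moved. So $S_n=\bar S_a(A')+O(a^q)=S_*+O(a^2)$.

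\emph{The tubular neighbourhood.} The map $(h,z)\mapsto hU_z$, where $h$ is a gauge transformation, has derivatives of size at most $n^C$ up to third order. It is therefore enough to show that, modulo $\ZZ_N$, it has an $n^C$-Lipschitz inverse.

Suppose that $hU_{z'}$ and $U_z$ differ by at most $\epsilon\le a^{10}$ on each link. Their central fields outside the core then agree, and $h$ is uniformly Lipschitz in smooth gauges. By the Arzel\`a--Ascoli theorem, $z'=z+y$ with $y=o(1)$. Parallel transport along $y$ gives a gauge in which
\[
U_{z+y}=\ee^{a\xi}U_z,\qquad \xi=y\cdot\psi+o(|y|)\quad\text{uniformly}.
\]
Thus $\|\nabla h\|_\infty\le C(|y|+n\epsilon)$. By \eqref{eq:irr}, $h$ is a central constant times $\ee^\lambda$, where $\lambda$ obeys the same bound. It follows that $y\cdot\psi-d\lambda=O(n\epsilon)+o(|y|)$ uniformly.

Pair this with $\psi_\mu$, which is integrable and has $d^*\psi_\mu=O(a)$ in $L^1$. We obtain $|y|\le Cn\epsilon$, and hence the same bound for $\lambda$.

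\emph{Growth.} In a tube of radius $n^{-C}$ around $\cK_1$, the bound \eqref{eq:growth} follows from \eqref{eq:approx}, \eqref{eq:coerc} and Taylor's theorem. Now minimize $S$ over the complement of the open tube. Either the minimizer lies on the boundary of the tube, or it is a critical point, in which case $S>S_*+\eta_0$. Configuration space has diameter at most $n^C$, so \eqref{eq:growth} follows everywhere.

\emph{The case $j=0$.} If $S\le\eta^2a^4$, all cells are quiet. Lemma~\ref{lem:gauge} then puts $U$ within $n^C\sqrt S$ of the orbit of a flat central field. For larger $S$, the diameter bound gives \eqref{eq:growth}. The remaining statements follow from \eqref{eq:poinc} as above, with no parameter $z$. \qed

\section{The one-loop determinant}

We prove Proposition~\ref{prop:det}. Centre the instanton at $w=0$. For $i=0,1$, let $\kappa(t,x)$ be the trace of the diagonal kernel of $\ee^{-t\Delta_i(U_z)}$, per unit volume. Let $\kappa^0(t,x)$ be the same quantity for the trivial field, and put
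\[
\Theta_i^a(t)=a^4\sum_x\big(\kappa(t,x)-\kappa^0(t,x)\big).
\]
By Frullani's formula,
\begin{equation}\label{eq:frullani}
\log\frac{\det'\Delta_i(U_z)}{\det\Delta_i(1)}=-\int_0^\infty\Big(\Theta^a_i(t)-\sum_{\lambda\ \rm omitted}(\ee^{-t\lambda}-\ee^{-t})\Big)\frac{dt}t ,
\end{equation}
where nothing is omitted for $i=0$.

\emph{The Duhamel series.} Work on the cover $\ZZ^4$ in lattice units, with $x$ as the origin. Put $\tau=t/a^2$ and $\cA=\log U$. Then $a^2\Delta_i=-\Delta+V$, where $V$ has finite range and its coefficients are smooth equivariant functions of the nearby values of $\cA$. Expand by degree:
\[
V=V_1+V_2+O(|\cA|^3).
\]
Two facts about $V_1$ will be used.
\begin{itemize}
\item Its colour trace vanishes, because $\mathfrak{su}(N)$ has no invariant linear functional.
\item It has the form $O(\cA)\partial+O(\partial\cA)$, where $\partial$ is the ordinary difference. Indeed, a constant $\cA$ with a single non-zero component is flat, and for it $V_1$ is $\ad\cA$ times a difference operator. The general case follows by linearity.
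\end{itemize}
Put $\ell=\max(1,\sqrt\tau)$. For $u\le\tau$ and $m=0,1$, the free heat kernel $p_u$ obeys
\begin{equation}\label{eq:free}
\|\ee^{2|y|/\ell}\partial^mp_u\|_1\le C(1+u)^{-m/2},\qquad\|\ee^{2|y|/\ell}\partial^mp_u\|_\infty\le C(1+u)^{-2-m/2}.
\end{equation}
In each Duhamel term, use the second bound on the longest time interval and the first bound on the others. If the continuum potential has bounded derivatives, this shows that the series converges for $t\le1$, uniformly in $a$.

The weights in \eqref{eq:free} and the semigroup law also give locality. Changing the field at distance $r\ge1$ from $x$ changes $\kappa(t,x)$ by $O(\sqrt t\,\ee^{Ct-r})$. For large $|w|$ we may therefore cut off the canonical potential to the disc of radius $|w|/2$ around $w$, where it is $O(\ee^{-c|w|})$. In this way all the errors below acquire a summable factor $\ee^{-c|w|}$. In particular,
\begin{equation}\label{eq:local}
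|\kappa(t,x)-\kappa^0(t,x)|\le C\ee^{Ct-c|w|}\qquad(t\ge1).
\end{equation}
For fixed $t$, each Duhamel term converges by the local central limit theorem. So $\Theta^a_i(t)$ tends to its continuum analogue $\Theta_i(t)$ on $X$.

\emph{Large times.} Let $\kappa'$ be $\kappa$ with the omitted modes removed. By Proposition~\ref{prop:class}(iii), both $\kappa'$ and $\kappa^0$ are $O(\ee^{-ct})$ for $t\ge1$. Using \eqref{eq:local} with $t$ a small multiple of $|w|$, we see that the omitted modes decay exponentially in $|w|$. Hence
\[
|\kappa'-\kappa^0|\le C\min\big(\ee^{-ct},\ee^{Ct-c|w|}\big)\le C\ee^{-c'(t+|w|)} .
\]
By dominated convergence, the part $t\ge1$ of \eqref{eq:frullani} has a finite limit. So does the contribution of the omitted modes to the part $t\le1$.

\emph{Small times.} Let $a^2\le t\le1$. By \eqref{eq:free}, terms which wind around the torus contribute $O(\sqrt t)$ to $\Theta^a_i$. The remaining term is invariant under gauge transformations on the cover. A compactly supported gauge transformation arranges that
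\[
\cA_\mu(y)=\tfrac12a^2\sum_\nu y_\nu F_{\nu\mu}(x)+O\big(a^3(1+|y|)^2\big),
\]
with the corresponding bound on differences. Here $F$ is the curvature of the continuum instanton.

By \eqref{eq:free}, a Duhamel term for $\kappa$ is bounded by $Ct^{-2}$ times the following factors:
\begin{itemize}
\item $t$ for each $V_1$;
\item $t^2$ for each $V_2$;
\item $t^3$ for each cubic remainder.
\end{itemize}
In terms with more than three insertions we use these gains for three of them, and plain boundedness for the rest. Replacing $\cA$ by the error term above gains a further factor $\sqrt t$.

The term with a single $V_1$ has zero trace. Up to $O(\sqrt t)$ there remain the term with one $V_2$ and the term with two factors $V_1$, both evaluated on the linear potential. They form a quadratic expression in $F(x)$ whose coefficients are bounded functions of $\tau$ alone. Summing over $x$ gives
\begin{equation}\label{eq:scaling}
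\Theta_i^a(t)=\vartheta_i(t/a^2)+O(\sqrt t)\qquad(0<t\le1),
\end{equation}
with $\vartheta_i$ bounded and independent of $a$ and $z$. For $t\le a^2$ every Duhamel term carries a factor $\tau$. So \eqref{eq:scaling} holds there too, and $\vartheta_i(\tau)=O(\tau)$.

In Fourier variables the factors $y_\nu$ become derivatives. Hence $\vartheta_i$ is a finite sum of terms
\[
\tau^m\int_{[-\pi,\pi]^4}P(p)\,\exp\Big(-4\tau\sum_\mu\sin^2\frac{p_\mu}2\Big)\,dp
\]
with trigonometric polynomials $P$. It therefore has an asymptotic expansion in integer powers of $\tau$. Being bounded, it equals $\vartheta_i(\infty)+O(1/\tau)$.

Letting $a\to0$ and then $t\to0$ in \eqref{eq:scaling} identifies $\vartheta_i(\infty)$ with $\Theta_i(0+)$. By dominated convergence,
\begin{equation}\label{eq:log}
\int_0^1\Theta^a_i(t)\frac{dt}t=\int_0^{n^2}\vartheta_i(\tau)\frac{d\tau}\tau+\mathrm{const}+o(1)=2\,\Theta_i(0+)\log n+\mathrm{const}+o(1).
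\end{equation}

\emph{The coefficient.} Consider an operator $\nabla^*\nabla+E$ on a flat four-manifold, with bundle curvature $\Omega$. Up to a divergence, the constant term of its heat trace density is \cite{Gil75}
\[
\frac1{16\pi^2}\tr\Big(\frac1{12}\sum_{\mu,\nu}\Omega_{\mu\nu}^2+\frac12E^2\Big).
\]
In our case $\Omega=\ad F$. For $\Delta_0$ we have $E=0$, and for $\Delta_1$ we have $E_{\mu\nu}=-2\ad F_{\mu\nu}$. Also $\tr(\ad Y)^2=-2N|Y|^2$ and $\int\sum_{\mu,\nu}|F_{\mu\nu}|^2=2S_*$. Therefore
\[
\Theta_0(0+)=-\frac{NS_*}{48\pi^2}=-\frac16,\qquad \Theta_1(0+)=4\,\Theta_0(0+)+\frac{NS_*}{2\pi^2}=\frac{10}3 .
\]
By \eqref{eq:frullani} and \eqref{eq:log}, the logarithm of the ratio in Proposition~\ref{prop:det} is
\[
\big(\Theta_1(0+)-2\,\Theta_0(0+)\big)\log n+\mathrm{const}+o(1)=\frac{11}3\log n+\mathrm{const}+o(1).
\]
By Lemma~\ref{lem:cont} and reflection symmetry, the constant is the same at every point of $\cK_1$. It defines $\log D_N$. \qed

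\end{document}
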